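\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcsech}{arcsech}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}

\begin{document}

\title{Bond dimension of the ground state in critical quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the approximation by matrix product states of the ground state of a critical chain of $N$ spins. The chains have a translation invariant interaction of finite range and are quadratic in Fermi operators. They include the critical Ising and XX models and realize every central charge $c\in\{\frac12,1,\frac32,\dots\}$. We prove that the best overlap attainable with bond dimension $D$ passes from $0$ to $1$ at
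\[
D=N^{c/6+\sqrt{c/3}+o(1)},
\]
and we compute the exponent of the error above this threshold. Thus the upper bound of Verstraete and Cirac is sharp, although a single cut forces only $D\ge N^{c/6-o(1)}$. For Gaussian matrix product states the threshold is $\log_2D\sim c\log^2N/(2\pi^2)$, which settles a question left open by Franco-Rubio and Cirac. The entanglement spectrum is controlled by a scalar Riemann-Hilbert problem on a hyperelliptic curve, following an idea of Its, Mezzadri and Mo.
\end{abstract}

\tableofcontents

\section{Introduction}

Matrix product states were introduced by Fannes, Nachtergaele and Werner~\cite{FNW} in 1992, and they are the trial states of White's density matrix renormalization group~\cite{White}. A state of an open chain of $N$ spins is a matrix product state of \emph{bond dimension} $D$ exactly when its Schmidt rank is at most $D$ across each of the $N-1$ cuts~\cite{PVWC}. The cost of a computation is a power of $D$, so one would like to know how large $D$ has to be.

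At a critical point the entanglement across a cut diverges with $N$. This was observed by Vidal \textit{et al.}~\cite{VLRK}, derived for the XX model by Jin and Korepin~\cite{JK}, and described in conformal field theory by Calabrese and Cardy~\cite{CC}. If $c$ is the central charge, the reduced density matrix $\rho$ of one half of an open chain is expected to satisfy
\begin{equation}\label{cft}
\tr\rho^\alpha=N^{\frac c{12}(\frac1\alpha-\alpha)+o(1)} .
\end{equation}

Verstraete and Cirac~\cite{VC} proved that the error of a suitable truncation is at most twice the sum over all cuts of the discarded Schmidt weights. From~(\ref{cft}) they concluded that polynomial bond dimension suffices. When their bound is optimized over $\alpha$, the exponent is
\begin{equation}\label{gc}
\gamma_c=\frac c6+\sqrt{\frac c3}.
\end{equation}
Further upper bounds were given by Huang~\cite{Huang} for local observables, and recently by Cirac and Trivedi~\cite{CT} for tensor networks describing critical free fermions. The lower bounds known to us, such as those of Schuch \textit{et al.}~\cite{SWVC}, examine one cut. For a fixed error they cannot go beyond the exponent $c/6$. For the Ising chain this leaves the exponent between $0.083$ and $0.492$, and for the XX chain between $0.166$ and $0.745$.

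The number~(\ref{gc}) has appeared in another context. Tagliacozzo \textit{et al.}~\cite{Tag} found numerically that a finite bond dimension produces a length scale $D^\kappa$. Pollmann \textit{et al.}~\cite{PMTM}, using the entanglement spectrum of Calabrese and Lefevre~\cite{CL}, gave a heuristic argument for $\kappa=1/\gamma_c$. Pirvu \textit{et al.}~\cite{Pirvu} observed a crossover at $N\propto D^\kappa$ in finite chains; see~\cite{Hod} for recent work. These papers concern states obtained by minimizing the energy, and they contain no lower bound on the bond dimension needed to represent the ground state.

For free fermions it is natural to require that the matrix product state be Gaussian. Franco-Rubio and Cirac~\cite{FRC} proved for the XX model that $D$ must then grow faster than any power of $N$. They noted that their method gives neither a better lower bound nor an upper bound. On heuristic and numerical grounds they proposed that $\log D$ is of order $\log^2N$.

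Its, Jin and Korepin~\cite{IJK} computed the entropy of the XY model from a block-Toeplitz determinant, and Its, Mezzadri and Mo~\cite{IMM} extended the computation to interactions of any finite range. The key observation of~\cite{IMM} is that the symbol becomes diagonal on a hyperelliptic curve. Its Wiener-Hopf factorization is then a scalar problem with a constant jump, and the entropy diverges logarithmically when branch points pinch the unit circle.

In this paper we determine both thresholds for the chains of~\cite{IMM} at their conformal critical points. We use the scalar problem on the curve to build rational approximants of the symbol. They give the upper bound in~(\ref{cft}), with the sharp constant, at every cut of an open chain. For the lower bound we first cool the approximating state in imaginary time. We then find a cut at which it imitates the ground state so accurately, scale by scale, that it must contain even the rare and highly entangled components of the ground state. The filter that extracts these components is a form of entanglement concentration~\cite{BBPS}. Its design follows the barrier arguments for branching random walks~\cite{Bramson}, and the cooling step is in the spirit of approximate ground state projections~\cite{ALV}.

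\section{Statement of results}

Let $q(z)=\sum_{r=-R}^Rt_rz^r$ have real coefficients. On $N$ spins we consider
\begin{equation}\label{ham}
H_N=i\sum_{j,k=1}^Nt_{j-k}\,a_jb_k,\qquad
a_j=\sigma^z_1\cdots\sigma^z_{j-1}\sigma_j^x,\quad
b_j=\sigma^z_1\cdots\sigma^z_{j-1}\sigma_j^y .
\end{equation}
We assume that $q$ has $\nu\ge1$ zeros $\zeta_1,\dots,\zeta_\nu$ on the unit circle, all simple, and we set $c=\nu/2$. The critical Ising chain is $q=1-z$, with $c=\frac12$. The XX chain is $q=z+z^{-1}$, with $c=1$.

Let $\psi$ be the normalized ground state. If it is degenerate, $\psi$ may be any of the Gaussian ground states constructed in section~\ref{s:model}. Define
\[
F_N(D)=\max_\phi|\langle\phi,\psi\rangle|^2,
\]
where $\phi$ runs over the unit vectors of Schmidt rank at most $D$ across every cut. No translation invariance or other symmetry is imposed on $\phi$. Let $F_N^{\rm G}(D)$ be the same maximum restricted to \emph{Gaussian} states, that is, vacua of $N$ Fermi operators linear in the $a_j$ and $b_j$.

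Our two main results are the following.

\begin{theorem}\label{t1}
Let $\gamma_c$ be given by~(\ref{gc}) and let $N\to\infty$.
\begin{enumerate}
\item[(i)] If $\gamma>\gamma_c$, then
\[
1-F_N(N^\gamma)=N^{1-\frac3c\left(\gamma-\frac c6\right)^2+o(1)}.
\]
\item[(ii)] If $0<\gamma<\gamma_c$, then
\[
F_N(N^\gamma)\le\exp\left(-N^{1-\gamma/\gamma_c-o(1)}\right).
\]
\end{enumerate}
In particular, for each fixed $\epsilon\in(0,1)$ the least $D$ with $F_N(D)\ge1-\epsilon$ is $N^{\gamma_c+o(1)}$.
\end{theorem}

\begin{theorem}\label{t2}
For each fixed $\epsilon\in(0,1)$ the least $D$ with $F^{\rm G}_N(D)\ge1-\epsilon$ satisfies
\[
\log_2D=\left(\frac c{2\pi^2}+o(1)\right)\log^2N .
\]
\end{theorem}

The upper bound on $D$ in theorem~\ref{t1} rests on an estimate for the reduced density matrix $\rho_x$ of the first $x$ spins.

\begin{proposition}\label{p1}
For $0<\alpha<1$,
\[
\max_{1\le x<N}\tr\rho_x^\alpha\le N^{\frac c{12}(\frac1\alpha-\alpha)+o(1)}.
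\]
\end{proposition}

\begin{remark}
Theorem~\ref{t1} says that the longest chain whose ground state can be represented with bond dimension $D$ has length $D^{1/\gamma_c+o(1)}$. This is the exponent of~\cite{PMTM}, now obtained for the overlap. We make no claim about minimizers of the energy, and we do not prove that the rate in~(ii) is optimal.
\end{remark}

\begin{remark}
Theorem~\ref{t2} confirms the order of growth proposed in~\cite{FRC}. The estimate there, made for the XX model on a ring, has leading term $\pi^{-2}\log^2N$. Our constant is half as large, because long wavelengths need to be reproduced less accurately than short ones.
\end{remark}

Throughout, $L=\log N$. The letter $C$ denotes constants that may depend on $q$ and on fixed parameters, but not on $N$, the cut or the approximating state.

\section{Critical spin chains and their Schmidt spectrum}\label{s:model}

For a function $h=\sum h_rz^r$ on the unit circle let $T_N[h]=(h_{j-k})_{j,k=1}^N$, and let $T[h]$ be the corresponding operator on $\ell^2(\mathbb Z)$. Put $g=q/|q|$ and $Q=T_N[q]$. Write $Q=O|Q|$ with $O$ real orthogonal. Since $Q$ has a triangular invertible submatrix of size at least $N-R$, its kernel has dimension at most $R$.

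For $f\in\mathbb R^N$ let $a(f)=\sum f_ja_j$ and $b(f)=\sum f_jb_j$, and put
\[
d(f)=\tfrac12\bigl(a(Of)+ib(f)\bigr),\qquad d_j=d(e_j),\qquad \cN=\sum_jd_j^*d_j .
\]
The $d_j$ are Fermi operators and $H_N=2\sum|Q|_{jk}d_j^*d_k-\tr|Q|$. We take $\psi$ to be their vacuum, so that $\langle\psi,ia_jb_k\psi\rangle=-O_{jk}$. The same construction attaches a Gaussian state to every orthogonal matrix.

Fix a cut $x$, between the sites $x$ and $x+1$. For a matrix $M$ we denote by $M^{(x)}$ its block with rows $j\le x$ and columns $k>x$. For $p>0$, $\|M\|_p^p$ is the sum of the $p$-th powers of the singular values. For a vector, $\|\phi\|_p^p$ is the sum of the $p$-th powers of its Schmidt coefficients at the cut. When $p\le1$ the function $\|\cdot\|_p^p$ is subadditive~\cite{McC}.

An operator $A\otimes B$ that factors across the cut multiplies $\|\phi\|_p$ by at most $\|A\|\|B\|$. If $f$ is supported on one side of the cut, then $a(f)$ and $b(f)$ factor in this way. Hence
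\begin{equation}\label{maj}
\|a(f)\phi\|_p^p\le2\|\phi\|_p^p\qquad\text{for all unit vectors $f$ and } p\le1 .
\end{equation}

A \emph{system of pairs} with parameters $\beta_i\ge0$ consists of two real orthonormal families $\{f_i^\pm\}$ and $\{h_i^\pm\}$. The vectors marked $-$ are supported to the left of the cut, and those marked $+$ to the right. We put
\begin{equation}\label{pair}
\tilde f_i^-=\tanh\beta_i\,h_i^--\sech\beta_i\,h_i^+,\qquad
\tilde f_i^+=\sech\beta_i\,h_i^-+\tanh\beta_i\,h_i^+ .
\end{equation}
The projections $n_i^\pm=\frac12\bigl(1+ia(h_i^\pm)b(f_i^\pm)\bigr)$ commute, and each acts on one side of the cut only. Let $\pi_\beta$ be the law on $\{0,1\}$ with $\pi_\beta(1)=1/(1+e^{2\beta})$, and let $\PP=\prod_i\pi_{\beta_i}$. For a set $A$ of configurations $\omega=(\omega_i)$, let $\Pi_A$ be the joint spectral projection of the $n_i^-$ on $A$. The next lemma is a version of the decomposition of Botero and Reznik~\cite{BR}.

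\begin{lemma}\label{l:pairs}
Suppose that $\Psi$ is annihilated by all the operators $a(\tilde f_i^\pm)+ib(f_i^\pm)$. Then there is a vector $\Psi_0$ of the same norm, with $n_i^\pm\Psi_0=0$, such that the Schmidt coefficients of $\Pi_A\Psi$ are the products of the numbers $\PP(\omega)^{1/2}$, $\omega\in A$, with the Schmidt coefficients of $\Psi_0$. In particular $\|\Pi_A\Psi\|^2=\PP(A)\|\Psi\|^2$.
\end{lemma}

\begin{proof}
Let $X_i=a(h_i^-)a(h_i^+)$. Conjugation by the unitary operator $\pi_{\beta_i}(0)^{1/2}+\pi_{\beta_i}(1)^{1/2}X_i$ sends $a(h_i^\pm)$ to $a(\tilde f_i^\pm)$. Undoing all these rotations turns $\Psi$ into a vector $\Psi_0$ with $n_i^\pm\Psi_0=0$, and
\[
\Psi=\sum_\omega\PP(\omega)^{1/2}\prod_iX_i^{\omega_i}\,\Psi_0 .
\]
Each $X_i$ is a tensor product of two unitary operators. The term indexed by $\omega$ has $n_i^-=n_i^+=\omega_i$. Different terms are therefore orthogonal on both sides of the cut.
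\end{proof}

The cosine-sine decomposition of $O$ provides a system of pairs with $Of_i^\pm=\tilde f_i^\pm$, in which the $\sech\beta_i$ are the non-zero singular values of $O^{(x)}$. On the orthogonal complement of the $f_i^\pm$ the matrix $O$ preserves the two sides. For $\Psi=\psi$ the vector $\Psi_0$ is then a product state. Consequently $\psi$ has Schmidt rank $2^{\operatorname{rank}O^{(x)}}$, and
\begin{equation}\label{renyi}
\log\tr\rho_x^\alpha=\sum_i\varphi_\alpha(\beta_i),\qquad
\varphi_\alpha(\beta)=\log(1+e^{-2\alpha\beta})-\alpha\log(1+e^{-2\beta}).
\end{equation}
For $0<\alpha<1$ the function $\varphi_\alpha$ decreases to zero, and $\int_0^\infty\varphi_\alpha=\frac{\pi^2}{24}(\frac1\alpha-\alpha)$.

\section{The Riemann-Hilbert problem on the hyperelliptic curve}

For small $m>0$ consider the symbol $h_m=q/\sqrt{|q|^2+m^2}$. It extends to the meromorphic function $q/y$ on the curve
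\begin{equation}\label{curve}
\Lie:\quad y^2=q(z)q(1/z)+m^2 .
\end{equation}
The genus $\mathsf g$ of $\Lie$ is bounded in terms of $R$. Near each $\zeta_\mu$ there are two simple branch points $\zeta_\mu\bigl(1\pm m/|q'(\zeta_\mu)|+O(m^2)\bigr)$. The other branch points stay at distance greater than some $\delta_0>0$ from the unit circle.

\begin{lemma}\label{l:curve}
There is $m_0>0$ such that for $m\le m_0$, $\beta>0$ and all $N$ and $x$, the number of singular values of $T_N[h_m]^{(x)}$ exceeding $\sech\beta$ is at most
\begin{equation}\label{count}
\frac\beta{\pi^2}\Bigl(\nu\log\frac1m+C\Bigr)+C ,
\end{equation}
where $C$ depends only on $q$.
\end{lemma}

That a capacity governs such counts is a classical theme of rational approximation~\cite{Gon}. Here we need the additive constant to be uniform as the curve degenerates.

\begin{proof}
Let $\Lie_+$ be the part of $\Lie$ above $|z|<1$. Its boundary consists of two circles $\Xi_\pm$, on which $\pm y>0$. They are exchanged by $\iota(z,y)=(z,-y)$ and fixed pointwise by $(z,y)\mapsto(z,y)^*=(1/\bar z,\bar y)$.

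As in~\cite{IMM}, we look for a function $f$, meromorphic on $\Lie\setminus\Xi_+$, with the constant jump
\[
f_+=e^\beta f_-\quad\text{on }\Xi_+ ,
\]
where $f_+$ is the boundary value from $\Lie_+$. Such a function is a section of a line bundle of degree zero. By the Riemann-Roch theorem there is a non-zero solution with at most $\mathsf g$ poles, and so with at most $\mathsf g$ zeros. It can be written with theta functions, but we only need these two counts.

On $\Lie_+$ put $v(P)=f(P)/\overline{f(P^*)}$ and $w=v/(v\circ\iota)$. Then $w$ is meromorphic up to the boundary, has at most $4\mathsf g$ zeros and $4\mathsf g$ poles, and satisfies
\[
w\circ\iota=1/w,\qquad |w|=e^{\pm\beta}\ \text{ on }\Xi_\pm .
\]
The function
\[
r=\frac qy\,\tanh\beta\;\frac{w-1}{w+1}
\]
is invariant under $\iota$, so it is a meromorphic function of $z$ in the closed unit disc. When $|w|=e^\beta$ we have $|w+e^{2\beta}|=e^\beta|w+1|$. Thus on the unit circle
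\[
|h_m-r|=|h_m|\,\frac2{e^{2\beta}+1}\left|\frac{w+e^{2\beta}}{w+1}\right|\le\sech\beta .
\]
It follows that $\|T_N[h_m-r]^{(x)}\|\le\sech\beta$. By Kronecker's theorem, the rank of $T_N[r]^{(x)}$ is at most the number of poles of $r$ in the disc. It remains to bound this number by~(\ref{count}).

The number of poles is at most $C$ plus half the number of zeros of $w+1$ in $\Lie_+$. Since $|w|>1$ on $\Xi_+$ and $|w|<1$ on $\Xi_-$, the argument principle bounds the number of these zeros by $W+4\mathsf g$, where $W$ is the winding number of $w$ along $\Xi_+$.

Let $u$ be harmonic in $\Lie_+$ with $u=\pm1$ on $\Xi_\pm$, and put
\[
\mathcal D=\int_{\Xi_+}\partial_nu=\frac12\int_{\Lie_+}|\nabla u|^2 .
\]
Green's formula for $\log|w|$ and $U=(1+u)/2$ reads
\[
2\pi W-\beta\mathcal D=2\pi\sum_{\text{zeros of }w}U-2\pi\sum_{\text{poles of }w}U\le8\pi\mathsf g .
\]
Hence $r$ has at most $\beta\mathcal D/4\pi+C$ poles.

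Finally we estimate $\mathcal D$. Remove from the unit disc the disc $|z|\le1-\delta_0$ and the radial segments that join it to the remaining branch points. On what is left, $y$ is single valued. If $V$ equals $1$ on the unit circle and $0$ on the removed set, then $\pm V$ on the two sheets has the same boundary values as $u$. Therefore $\mathcal D\le\int_{|z|<1}|\nabla V|^2$.

Let $\zeta'$ be the radial projection on the unit circle of one of the $\nu$ nearby branch points. Write $\log(z/\zeta')=-se^{i\vartheta}$ with $|\vartheta|\le\pi/2$, and take $V=2|\vartheta|/\pi$ for $Cm\le s\le1/C$. This region contributes $\frac4\pi\log\frac1m+O(1)$. In the regions $s\le Cm$ (by scaling), and in the rest of the disc, $V$ can be extended with bounded energy. So $\mathcal D\le\frac{4\nu}\pi\log\frac1m+C$, which gives~(\ref{count}).
\end{proof}

\section{The R\'enyi entropy of the open chain. The upper bound}

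The ends of the chain are dealt with by the following lemma, which is proved in appendix~A.

\begin{lemma}\label{l:ends}
Let $0<p\le1$ and $x_*=\min(x,N-x)$. Then
\begin{enumerate}
\item[(a)] $\|O-T_N[g]\|_p^p\le CL$;
\item[(b)] $\|O^{(x)}\|_p^p\le C\log(2x_*)$;
\item[(c)] if $m=L^2/x_*\le m_0$, then $\|O^{(x)}-T_N[h_m]^{(x)}\|_p^p\le C\log L$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of proposition~\ref{p1}]
Take $p=\alpha$. By parts (b) and (c) we can write $O^{(x)}=X+Y$, where $\|Y\|_\alpha^\alpha\le C\log L$, and where $X$ is either $0$ or $T_N[h_m]^{(x)}$ with $1/N\le m\le m_0$. Let $n(s)$ be the number of singular values of $O^{(x)}$ above $s$. For $0<\eta<1$, Weyl's inequality and lemma~\ref{l:curve} give
\[
n(s)\le\frac{\nu L+C}{\pi^2}\arcsech\bigl((1-\eta)s\bigr)+C+C(\eta s)^{-\alpha}\log L .
\]
Put $\Phi(\sech\beta)=\varphi_\alpha(\beta)$. This function is increasing and $\Phi(s)=O(s^{2\alpha})$. By~(\ref{renyi}), $\log\tr\rho_x^\alpha=\int_0^1n(s)\,d\Phi(s)$. Divide by $L$, and let $N\to\infty$ and then $\eta\to0$. The upper limit is at most
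\[
\frac\nu{\pi^2}\int_0^\infty\varphi_\alpha(\beta)\,d\beta=\frac c{12}\Bigl(\frac1\alpha-\alpha\Bigr),
\]
uniformly in $x$.
\end{proof}

Let $\epsilon_x(D)$ be the sum of the eigenvalues of $\rho_x$ after the $D$ largest. Lemma~1 of~\cite{VC} states that there is a vector $\phi$ of bond dimension $D$ with $\|\psi-\phi\|^2\le2\sum_x\epsilon_x(D)$. Hence $1-F_N(D)\le2\sum_x\epsilon_x(D)$. The $D$-th eigenvalue of $\rho_x$ is at most $(\tr\rho_x^\alpha/D)^{1/\alpha}$, so
\[
\epsilon_x(D)\le D^{1-1/\alpha}(\tr\rho_x^\alpha)^{1/\alpha}.
\]
With $D=\lfloor N^\gamma\rfloor$ and $\alpha=c/(6\gamma)$, proposition~\ref{p1} yields
\begin{equation}\label{upper}
1-F_N(N^\gamma)\le N^{1-\frac3c(\gamma-\frac c6)^2+o(1)},\qquad\gamma>c/6 .
\end{equation}

\section{States with few quasi-particles}

For $\varrho>0$ let $\varrho_-=\min(1,\varrho)$ and $\varrho_+=\max(1,\varrho)$, and put
\[
\gamma_*(\varrho)=\varrho_-\Bigl(\frac c6+\sqrt{\frac{c\varrho_+}3}\Bigr).
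\]
This function is continuous and increasing, and $\gamma_*(1)=\gamma_c$.

\begin{proposition}\label{p2}
For all $\varrho,\varepsilon>0$ there is $p\in(0,1)$ with the following property. If $N$ is large and $\phi$ is a unit vector with $\langle\phi,\cN\phi\rangle\le N^{1-\varrho}$, then at some cut $\|\phi\|_p^p\ge N^{\gamma_*(\varrho)-\varepsilon}$.
\end{proposition}

We need approximate pairs that are localized at a given distance from the cut. They are constructed in appendix~B.

\begin{lemma}\label{l:cells}
Let $B,\delta>0$. For every sufficiently large $\ell$ with $e^\ell\in\mathbb N$ there is $s_0\in\mathbb N$ such that the following holds for all integers $s\ge s_0$. There is a system of pairs in $\ell^2(\mathbb Z)$, for the cut $x=0$, with these properties:
\begin{enumerate}
\item its parameters are the numbers $2\pi^2k/\ell$, $k=1,2,\dots$, not exceeding $B$, each repeated $2\nu$ times;
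\item its vectors are supported in $(-se^\ell,-s]$ or in $(s,se^\ell]$;
\item $\|T[g]f_i^\pm-\tilde f_i^\pm\|\le\delta$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of proposition~\ref{p2}]
\emph{Step 1: the parameters.} Let $0<\eta<\varrho_-/4$ and $p=\eta$. Define $\alpha\in(0,1)$ by $\frac c{12}(\frac1\alpha-1)^2=\varrho_+$, so that $\gamma_*(\varrho)=\varrho_-c/(6\alpha)$. Write $S(\cdot)$ for entropy and $S(\cdot|\cdot)$ for relative entropy. The integrals over $\beta>0$ of $\log(1+e^{-2\beta})$ and of $2\beta/(1+e^{2\beta})$ both equal $\pi^2/24$. Hence
\[
\frac\nu{\pi^2}\int_0^\infty S(\pi_{\alpha\beta})\,d\beta=\frac c{6\alpha},\qquad
\frac\nu{\pi^2}\int_0^\infty S(\pi_{\alpha\beta}|\pi_\beta)\,d\beta=\varrho_+ .
\]
Choose $B$ so that cutting off the first integral at $B$ loses less than $\eta$. The number $\delta$ will be fixed in step 3, in terms of $\eta$, $B$ and $\nu$ only. For the system of lemma~\ref{l:cells} put $J=\sum_iS(\pi_{\alpha\beta_i})$ and $I=\sum_iS(\pi_{\alpha\beta_i}|\pi_{\beta_i})$. After division by $\ell$ these are Riemann sums. We may thus fix $\ell$ so large that
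\begin{equation}\label{JI}
J\ge\Bigl(\frac c{6\alpha}-\eta\Bigr)\ell,\qquad I\le\varrho_+\ell .
\end{equation}
Let $T=\lfloor(\varrho_--3\eta)L/\ell\rfloor$. For $t=1,\dots,T$ we call the system with $s=s_0e^{(t-1)\ell}$ the \emph{$t$-th cell}. The cells have disjoint supports, so together they form one system of pairs. The total number $n$ of vectors $f_i^\pm$ is at most $\nu BL$.

\emph{Step 2: the cut.} Let $f$ be one of these vectors, in the $t$-th cell, and let $f_x$ be its translate by $x\in[N/3,2N/3]$. By Young's inequality, $\sum_xf_xf_x^T$ has norm at most $\|f\|_{\ell^1}^2\le s_0e^{t\ell}$. Using lemma~\ref{l:ends}(a) with $p=1$, we get
\[
\sum_x\|d(f_x)\phi\|^2\le s_0e^{t\ell}N^{1-\varrho},\qquad
\sum_x\|(O-T_N[g])f_x\|^2\le CL^2e^{t\ell}.
\]
By Markov's inequality there is one $x$ at which, for all $n$ vectors, the terms of these sums are at most $CL/N$ times the right-hand sides. We fix this cut, translate the system of pairs to it and drop the index $x$. Since $e^{t\ell}\le N^{1-3\eta}$, for large $N$ and $f$ in the $t$-th cell we have
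\begin{equation}\label{good}
\|d(f)\phi\|^2\le CLe^{t\ell}N^{-\varrho},\qquad\|Of-\tilde f\|\le2\delta .
\end{equation}

\emph{Step 3: making the pairs exact.} Let $V$ and $V'$ be the spans of the orthonormal families $\{Of\}$ and $\{\tilde f\}$. The squared sines of their principal angles sum to at most $4\delta^2n$. Rotating the principal vectors of $V$ onto those of $V'$ gives an orthogonal matrix $u_1$ with $u_1V=V'$ and $\|u_1-1\|_2\le4\delta\sqrt n$. Let $u_2$ send each $u_1Of$ to $\tilde f$ and fix the orthogonal complement of $V'$. Then $\|u_2-1\|_2\le6\delta\sqrt n$.

Put $u=u_2u_1$. If $\det u=-1$, compose it with a reflection that fixes $V+V'$. Now $uOf=\tilde f$, and $u$ is a product of at most $n+1$ rotations in orthogonal planes. Their angles satisfy $\sum\vartheta_k^2\le C_0(\delta^2n+1)$ with an absolute constant $C_0$.

Each rotation is implemented by an operator $\cos\frac{\vartheta_k}2+\sin\frac{\vartheta_k}2\,a(v_k)a(v_k')$ with $v_k$, $v_k'$ orthonormal. Let $U$ be their product and $\phi'=U\phi$. By~(\ref{maj}) and H\"older's inequality, if $\delta$ is small enough in terms of $\eta$, $B$ and $\nu$, then for large $N$
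\begin{equation}\label{rot}
\|\phi'\|_p^p\le\exp\Bigl(4\sum_k|\vartheta_k|^p\Bigr)\|\phi\|_p^p\le N^\eta\|\phi\|_p^p .
\end{equation}
Moreover $Ud(f)U^*=\frac12\bigl(a(\tilde f)+ib(f)\bigr)$. Let $G_t$ be the projection on the common kernel of these operators for $f$ in the first $t$ cells, with $G_0=1$. From~(\ref{good}),
\begin{equation}\label{Gt}
\|(G_{t-1}-G_t)\phi'\|^2\le CLe^{t\ell}N^{-\varrho}.
\end{equation}
In particular $\Psi=G_T\phi'$ has norm $1-o(1)$.

\emph{Step 4: the filter.} Let $\QQ=\prod_i\pi_{\alpha\beta_i}$. Denote by $\omega^t$ the part of a configuration that belongs to the first $t$ cells, and put
\[
\Lambda_t=\log\frac{\QQ(\omega^t)}{\PP(\omega^t)},\qquad A_t=\{\Lambda_t\ge tI-\eta L\},\qquad \Lambda_0=0 .
\]
Then $\PP(A_t)\le e^{-tI}N^\eta$. Let $A$ be the set on which
\[
|\Lambda_t-tI|\le\eta L\ \text{ for all }t\le T,\qquad\QQ(\omega)\le e^{-TJ}N^\eta .
\]
Under $\QQ$, both $\Lambda_t$ and $-\log\QQ(\omega^t)$ are sums of $t$ independent, identically distributed, bounded variables, with means $I$ and $J$ respectively. By Kolmogorov's inequality $\QQ(A)\ge\frac12$ for large $N$. Hence
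\begin{equation}\label{PA}
\PP(A)\ge\tfrac12e^{-TI}N^{-\eta},\qquad
\max_{\omega\in A}\frac{\PP(\omega)}{\PP(A)}\le w:=2e^{-TJ}N^{3\eta}.
\end{equation}

The vector $(G_{t-1}-G_t)\phi'$ lies in the range of $G_{t-1}$, and $A\subset A_{t-1}$. Apply lemma~\ref{l:pairs} to the first $t-1$ cells and use~(\ref{Gt}), (\ref{PA}) and~(\ref{JI}). This gives
\begin{align*}
\frac{\|\Pi_A(G_{t-1}-G_t)\phi'\|^2}{\PP(A)}
&\le\frac{\PP(A_{t-1})}{\PP(A)}\,CLe^{t\ell}N^{-\varrho}\\
&\le CL\,e^{(T-t+1)I+t\ell}N^{2\eta-\varrho}\\
&\le CL\,e^{T\ell\varrho_+}N^{2\eta-\varrho}\le CLN^{-\eta},
\end{align*}
because $\varrho_-\varrho_+=\varrho$ and $\varrho_+\ge1$. Summing the square roots over $t$, we obtain
\[
\|\Pi_A\phi'-\Pi_A\Psi\|=o\bigl(\PP(A)^{1/2}\bigr),\qquad\|\Pi_A\Psi\|^2=(1-o(1))\PP(A).
\]

\emph{Step 5: conclusion.} Let $\Omega$ and $\Omega_0$ be the normalizations of $\Pi_A\phi'$ and $\Pi_A\Psi$. Then $|\langle\Omega,\Omega_0\rangle|\ge\frac12$. By lemma~\ref{l:pairs} and~(\ref{PA}), all Schmidt coefficients of $\Omega_0$ are at most $\sqrt w$. Hence $\|\Omega\|_1\ge1/(2\sqrt w)$. As $\|\Omega\|_2=1$, H\"older's inequality gives
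\[
\|\Omega\|_p^p\ge\|\Omega\|_1^{2-p}\ge\tfrac14w^{p/2-1}.
\]
Since $\Pi_A$ acts on the left of the cut only,
\[
\|\phi'\|_p^p\ge\|\Pi_A\phi'\|_p^p\ge\tfrac18\PP(A)^{p/2}w^{p/2-1}.
\]
Insert~(\ref{JI}), (\ref{rot}), (\ref{PA}) and $p=\eta$. We find $\|\phi\|_p^p\ge N^{\gamma_*(\varrho)-C_1\eta}$ for large $N$, where $C_1$ depends only on $c$ and $\varrho$. It suffices to take $\eta\le\varepsilon/C_1$.
\end{proof}

\section{Evolution in imaginary time. The lower bound}

A large overlap with $\psi$ does not by itself make $\langle\phi,\cN\phi\rangle$ small enough. The next lemma removes this difficulty at a small cost in entanglement.

\begin{lemma}\label{l:cool}
Let $0<p,\tau\le1$. Let $\phi$ be a unit vector of bond dimension at most $D$ with $F=|\langle\phi,\psi\rangle|^2>0$, and let $\phi_\tau$ be the normalization of $e^{-\tau\cN}\phi$. Then
\[
\langle\phi_\tau,\cN\phi_\tau\rangle\le\frac1{2\tau}\log\frac1F,\qquad
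\|\phi_\tau\|_p^p\le DN^{C\tau^p}\ \text{ at every cut},
\]
where $C$ depends only on $q$ and $p$.
\end{lemma}

\begin{proof}
The function $Z(\tau)=\log\langle\phi,e^{-2\tau\cN}\phi\rangle$ is convex, vanishes at $0$ and is at least $\log F$. Hence
\[
2\langle\phi_\tau,\cN\phi_\tau\rangle=-Z'(\tau)\le-\frac{Z(\tau)}\tau\le\frac1\tau\log\frac1F .
\]

Now fix a cut and use the cosine-sine decomposition of $O$, with $s_i=\sech\beta_i$. It splits $\cN$ into commuting terms, $\cN=\cN'+\sum_i\cN_i$. Here $\cN'$ is a sum of operators that act on one side only, and
\begin{align*}
\cN_i&=\cN_i^0+\frac{i s_i}2\bigl(a(h_i^-)b(f_i^+)-a(h_i^+)b(f_i^-)\bigr),\\
\cN_i^0&=1+\tanh\beta_i\,(n_i^-+n_i^+-1).
\end{align*}
Put $W_i=e^{-\tau\cN_i}e^{\tau\cN_i^0}$, so that $\|W_i^{\pm1}-1\|\le C\tau s_i$. Then
\[
e^{-\tau\cN}\phi=\prod_iW_i\,\phi_0,\qquad\phi_0=e^{-\tau(\cN'+\sum\cN_i^0)}\phi .
\]
The vector $\phi_0$ has Schmidt rank at most $D$. Therefore $\|\phi_0\|_p^p\le D\|\phi_0\|^p$, and also $\|\phi_0\|\le e^{C\tau\sum s_i}\|e^{-\tau\cN}\phi\|$.

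The operator $W_i-1$ is a combination of the $16$ monomials in $a(h_i^\pm)$ and $b(f_i^\pm)$, with coefficients at most $C\tau s_i$. Each monomial is a tensor product of unitary operators. So $W_i$ multiplies $\|\cdot\|_p^p$ by at most $1+C(\tau s_i)^p$. Altogether $\|\phi_\tau\|_p^p\le D\exp(C\tau^p\sum s_i^p)$, and lemma~\ref{l:ends}(b) completes the proof.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t1}]
Let $\gamma>0$, and choose $\varrho$ and $\varepsilon>0$ with $\gamma_*(\varrho)>\gamma+2\varepsilon$. Take $p$ from proposition~\ref{p2}, and then $\tau$ with $C\tau^p\le\varepsilon$ in lemma~\ref{l:cool}. Suppose that $\log(1/F_N(N^\gamma))\le2\tau N^{1-\varrho}$ for some large $N$. Cooling an optimal vector then gives a state that satisfies the hypothesis of proposition~\ref{p2} and has $\|\cdot\|_p^p\le N^{\gamma+\varepsilon}$ at every cut. This is a contradiction.

Letting $\varrho$ decrease to $\gamma_*^{-1}(\gamma)$, we conclude that
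\[
\log\frac1{F_N(N^\gamma)}\ge N^{1-\gamma_*^{-1}(\gamma)-o(1)} .
\]
For $\gamma<\gamma_c$ we have $\gamma_*^{-1}(\gamma)=\gamma/\gamma_c$, which proves~(ii). For $\gamma>\gamma_c$ we have $\gamma_*^{-1}(\gamma)=\frac3c(\gamma-\frac c6)^2>1$. Since $1-F\ge\frac12\min(1,\log(1/F))$, this matches~(\ref{upper}) and proves~(i).
\end{proof}

\section{Gaussian matrix product states}

The purpose of this section is to prove theorem~\ref{t2}. The covariance matrix of a state has entries $\frac i2\langle[m,m']\rangle$, where $m$ and $m'$ run over the $a_j$ and $b_j$. We view it as an $N\times N$ matrix of $2\times2$ blocks.

Let $\Gamma$ and $\Gamma'$ be the covariance matrices of $\psi$ and of a Gaussian state $\phi$, and let $F=|\langle\phi,\psi\rangle|^2$. The Schmidt rank of $\phi$ at the cut $x$ is $2^r$, where $2r$ is the rank of $\Gamma'^{(x)}$~\cite{BR}. Both matrices are orthogonal, so $\langle\phi,\cN\phi\rangle=\frac18\|\Gamma-\Gamma'\|_2^2$. If $F>0$, the Bloch-Messiah normal form~\cite{BM} expresses $\phi$ as a product of independent pairs of quasi-particles, excited with some probabilities $\lambda_k$. Then $F=\prod(1-\lambda_k)$ and $\langle\phi,\cN\phi\rangle=2\sum\lambda_k$. Therefore
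\begin{equation}\label{HS}
1-F\le\tfrac18\|\Gamma-\Gamma'\|_2^2\le2\log(1/F).
\end{equation}
By lemma~\ref{l:ends}(a) with $p=\frac12$, the $k$-th singular value of $O-T_N[g]$ is at most $CL^2/k^2$. Hence there is a real matrix $Z$ with
\begin{equation}\label{Z}
\operatorname{rank}Z\le L^{3/2},\qquad\|O-T_N[g]-Z\|_2=o(1).
\end{equation}

Both halves of the proof use products of the kind introduced by Newman~\cite{New}, with graded nodes as in Ganelius~\cite{Gan}. Let $K(v)=\log\coth(|v|/2)$, so that $\int_{\mathbb R}K=\pi^2/2$. For $\vartheta>0$ let $v_l=\sqrt{2l/\vartheta}$, $l\ge1$. For large $V$ we have
\begin{align}
\sum_{l\ne j}K(v_j-v_l)&\le\frac{\pi^2}2\vartheta v_j+C,\label{n1}\\
\sum_{v_l\le V+\sqrt V}K(v-v_l)&\ge\frac{\pi^2}2\vartheta v-C\log V,\qquad0\le v\le V.\label{n2}
\end{align}
Indeed, the summands are unimodal functions of $l$, so they can be compared with
\[
\int_0^\infty K(v-v')\,\vartheta v'\,dv'=\frac{\pi^2}2\vartheta v+O(1).
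\]
In~(\ref{n2}) the unit interval of $l$ that contains the peak contributes $O(\log V)$ to the integral, and the tail beyond $V+\sqrt V$ contributes $O(1)$.

\subsection{Construction of the approximating state}

Fix $\eta>0$, and take $V=(1+\eta)L$ and $\vartheta=1/\pi^2$. Let $n=(1+o(1))V^2/(2\pi^2)$ be the number of nodes in~(\ref{n2}). Put $E_l=2e^{v_l-V}$ and
\[
B(E)=\prod_{l=1}^n\frac{E_l-E}{E_l+E},\qquad0\le E\le2 .
\]
By~(\ref{n2}), $B(E)^2\le\min(1,L^Ce^{-V}/E)$. For $E\le E_1$ we have $B\ge0$. For $E_1\le E\le2$ some factor has modulus at most $\tanh(v_1/2)$. So $1+B$ is bounded below by a positive constant.

Write $q=q_1\prod_\mu(1-\bar\zeta_\mu z)$, where $q_1$ has no zeros on the unit circle. Then $g$ is the product of $q_1/|q_1|$ and the functions $(1-\bar\zeta_\mu z)/E$, with $E=|1-\bar\zeta_\mu z|$. Replace each of the latter by
\[
\frac{1-\bar\zeta_\mu z}E\cdot\frac{1-B(E)}{1+B(E)} .
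\]
Apart from the factor $1-\bar\zeta_\mu z$, this is a rational function of $E^2=(1-\bar\zeta_\mu z)(1-\zeta_\mu/z)$ of degree at most $n/2$. It therefore has at most $n/2$ poles in the unit disc. It is uniformly bounded on the circle, and its squared $L^2$ error is at most $L^Ce^{-V}=o(1/N)$. The analytic function $q_1/|q_1|$ is within $1/N$ of a partial Fourier sum of order $CL$.

Multiplying these approximants, we obtain a rational function $r$ with real Fourier coefficients, at most $\nu n/2+CL$ poles in the disc, and $\|g-r\|_{L^2}^2=o(1/N)$. By~(\ref{Z}) and Kronecker's theorem, the matrix $X=T_N[r]+Z$ satisfies
\begin{equation}\label{X}
\|X-O\|_2=o(1),\qquad\max_x\operatorname{rank}X^{(x)}\le\Bigl(\frac{\nu(1+\eta)^2}{4\pi^2}+o(1)\Bigr)L^2 .
\end{equation}

It remains to make $X$ orthogonal. For $0\le t\le1$ factor $O+t(X-O)=O_t\Lambda_t$, with $O_t$ orthogonal and $\Lambda_t$ lower triangular with positive diagonal. Then $O_1^{(x)}$ is the product of $X^{(x)}$ with a diagonal block of $\Lambda_1^{-1}$. So $O_1$ obeys the rank bound in~(\ref{X}).

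We estimate $O_1-O$ as in the perturbation theory of the QR factorization~\cite{Stew}. Differentiation gives
\[
O_t^T\dot O_t+\dot\Lambda_t\Lambda_t^{-1}=O_t^T(X-O)\Lambda_t^{-1}.
\]
The first term is antisymmetric and the second is lower triangular. Since $\|\Lambda_t^{-1}\|\le2$, it follows that $\|\dot O_t\|_2\le2\sqrt2\,\|X-O\|_2$. Hence $\|O_1-O\|_2=o(1)$. By~(\ref{HS}), the Gaussian state attached to $O_1$ has $F\to1$. As $\eta$ is arbitrary and $\nu=2c$, this is the upper bound in theorem~\ref{t2}.

\subsection{The lower bound on the number of modes}

Let $\phi$ be Gaussian, with $F\ge1-\epsilon$ and Schmidt rank at most $2^r$ at every cut. By~(\ref{HS}) and~(\ref{Z}),
\[
T_N[\Phi]=\Gamma''+\mathcal E,\qquad
\Phi(z)=\begin{pmatrix}0&-g(z)\\ g(1/z)&0\end{pmatrix},
\]
where $\|\mathcal E\|_2\le C$ and $\operatorname{rank}\Gamma''^{(x)}\le2r+2L^{3/2}$ for all $x$.

We first separate the points $\zeta_\mu=e^{i\theta_\mu}$. Let $\chi_\mu$ be smooth functions with small disjoint supports, equal to $1$ near $\theta_\mu$. The symbols $\mathsf A_\mu=\chi_\mu\sgn(\theta-\theta_\mu)\Phi^{-1}$ and $\mathsf B_\mu=\chi_\mu$ are smooth, and
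\[
\mathsf A_\mu\Phi\,\mathsf B_{\mu'}=\delta_{\mu\mu'}\,\chi_\mu^2\sgn(\theta-\theta_\mu)\,I_2 .
\]
The coefficient of $z^{-k}$ on the right is $\delta_{\mu\mu'}\,i\zeta_\mu^k/(\pi k)\,I_2$, up to an error smaller than any power of $k$. Fix $0<\eta<\frac12$. Truncate the Fourier series of $\mathsf A_\mu$ and $\mathsf B_\mu$ at order $N^\eta/2$, and denote the resulting banded $N\times N$ matrices by the same letters.

For $x\in[N/3,2N/3]$ and $N^\eta\le j,k\le N/4$ we then have
\begin{equation}\label{entries}
(\mathsf A_\mu\Gamma''\mathsf B_{\mu'})_{x-j,\,x+k}
=\delta_{\mu\mu'}\frac{i\zeta_\mu^{j+k}}{\pi(j+k)}I_2-\mathcal E^{\mu\mu'}_{x-j,\,x+k}+O(N^{-10}),
\end{equation}
where $\mathcal E^{\mu\mu'}=\mathsf A_\mu\mathcal E\mathsf B_{\mu'}$ satisfies $\|\mathcal E^{\mu\mu'}\|_2\le C$. For fixed $x$, consider the matrix with the blocks~(\ref{entries}), rows $(\mu,j)$ and columns $(\mu',k)$. It factors through $\Gamma''^{(x)}$, so its rank is at most $2r+2L^{3/2}$. We shall exhibit a large invertible submatrix.

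Take $\vartheta=1/(2\pi^2)$, and put $y_l=N^{1-\eta}e^{-v_l}$ for those $l$ with $v_l\le(1-2\eta)L$. Their number is $n=\lfloor(1-2\eta)^2L^2/(4\pi^2)\rfloor$. Choose $x$ uniformly at random, and independently choose integers $j_l$ and $k_l$ uniformly in $[y_l,(1+L^{-4})y_l]$. The pair $(x-j_l,x+k_{l'})$ takes any given value with probability at most $CL^4/(N\max(y_l,y_{l'}))$. There are $O(L^4)$ pairs $(l,l')$. By Markov's inequality, for some choice the two error terms in~(\ref{entries}), at $j=j_l$ and $k=k_{l'}$, are all bounded by
\begin{equation}\label{err}
CL^4N^{-1/2}(y_ly_{l'})^{-1/4}.
\end{equation}

The inverse of the Cauchy matrix $\mathsf C=\bigl(1/(j_l+k_{l'})\bigr)$ is given by~\cite{Sch}
\[
|(\mathsf C^{-1})_{l'l}|=\frac{(j_l+k_l)(j_{l'}+k_{l'})}{j_l+k_{l'}}
\prod_{s\ne l}\frac{j_l+k_s}{|j_l-j_s|}\prod_{s\ne l'}\frac{j_s+k_{l'}}{|k_{l'}-k_s|}.
\]
The $v_l$ are at least $1/(CL)$ apart. Replacing $j_s$ and $k_s$ by $y_s$ therefore changes each of the $O(L^2)$ factors by a relative amount $O(L^{-3})$. From~(\ref{n1}) we get
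\begin{equation}\label{inv}
|(\mathsf C^{-1})_{l'l}|\le C(y_ly_{l'})^{1/2}e^{(v_l+v_{l'})/4}=CN^{(1-\eta)/2}(y_ly_{l'})^{1/4}.
\end{equation}

Multiply the rows and the columns of our submatrix by $y_l^{1/4}$ and $y_{l'}^{1/4}$. Up to phases and the factor $1/\pi$, the main term is then a direct sum of $2\nu$ copies of the rescaled Cauchy matrix. By~(\ref{inv}) its inverse has norm at most $CL^2N^{(1-\eta)/2}$. By~(\ref{err}) the error has norm at most $CL^6N^{-1/2}$. The product of these bounds tends to zero, so the submatrix is invertible. Thus $2r+2L^{3/2}\ge2\nu n$. Letting $\eta\to0$ gives
\[
r\ge\Bigl(\frac c{2\pi^2}-o(1)\Bigr)L^2 ,
\]
and theorem~\ref{t2} is proved. \qed

\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\section*{Appendix A. The ends of the chain}
\addcontentsline{toc}{section}{Appendix A. The ends of the chain}

We deduce lemma~\ref{l:ends} from a bound on integrals of resolvents.

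\begin{lemma}\label{l:res}
Let $0<p\le1$, $\varepsilon>0$ and $M\in\mathbb N$. Let $A$ be a Hermitian matrix with at most $M$ eigenvalues in $[-2\varepsilon,2\varepsilon]$. Let $Y(t)$, $t\in\mathbb R\setminus\{0\}$, be matrices such that the ranges of all the $(A+it)Y(t)$ lie in one subspace $\mathcal V$ of dimension at most $M$. Suppose that $\|Y(t)\|\le M/|t|$ for $|t|\le\varepsilon$, and that the principal value $\int_{-\varepsilon}^\varepsilon Y\,dt$ exists and has norm at most $M$. Put
\[
w_j=\int_{2^j\varepsilon\le|t|\le2^{j+1}\varepsilon}\|Y(t)\|\,dt,\qquad j\ge0 .
\]
Then $\bigl\|\int_{\mathbb R}Y\,dt\bigr\|_p^p\le C\bigl(1+\sum_jw_j^p\bigr)$, where $C$ depends only on $p$ and $M$.
\end{lemma}

\begin{proof}
Let $t_1=\pm2^{j+1}\varepsilon$ and let $t$ lie between $t_1/2$ and $t_1$. The matrix $G=i(t_1-t)(A+it_1)^{-1}$ has norm at most $\frac12$, and $A+it=(A+it_1)(1-G)$. So the range of $(1-G^k)Y(t)$ lies in $\sum_{l=1}^k(A+it_1)^{-l}\mathcal V$, which does not depend on $t$. For every $k\ge0$, the integral over the $j$-th window is therefore within $2^{-k}w_j$ of a matrix of rank at most $2Mk$. Its $\|\cdot\|_p^p$ is at most $Cw_j^p$.

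For $|t|\le\varepsilon$, project away the eigenvectors of $A$ with eigenvalues in $[-2\varepsilon,2\varepsilon]$ and repeat the argument with $t_1=0$. Now $\|G\|\le|t|/(2\varepsilon)$. For $k\ge1$ the integral is thus within $2M2^{-k}$ of a matrix of rank at most $M(k+1)$. As its norm is at most $M$, its $\|\cdot\|_p^p$ is bounded. Subadditivity concludes the proof.
\end{proof}

\begin{proof}[Proof of lemma~\ref{l:ends}]
Let
\[
\cQ_N=\begin{pmatrix}0&Q\\Q^T&0\end{pmatrix},
\]
and let $\cQ_\infty$ be its analogue on $\mathbb Z$. We regard both as banded matrices with two components at each site. The upper right corner of $\sgn\cQ_N$ differs from $O$ by a contraction of rank at most $R$, and that of $\sgn\cQ_\infty$ is $T[g]$. The matrix $T_n[q]$ differs from a circulant by a matrix of bounded rank, and the zeros of $q$ on the circle are simple. Hence $\cQ_n$ has a bounded number of eigenvalues in $[-2/n,2/n]$.

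For real $E$ we have, as principal values,
\begin{equation}\label{sgn}
\sgn E=\frac1\pi\int_{\mathbb R}\frac{dt}{E+it},\qquad
\frac E{\sqrt{E^2+m^2}}=\frac1\pi\int_{|t|>m}\frac{|t|}{\sqrt{t^2-m^2}}\,\frac{dt}{E+it}.
\end{equation}
The integral of $1/(E+it)$ over $|t|\le\varepsilon$ has modulus at most $\pi$.

(a) Let $P$ be the projection on the sites $1,\dots,N$. Take $A=\cQ_N$, $\varepsilon=1/N$ and
\[
Y(t)=(\cQ_N+it)^{-1}-P(\cQ_\infty+it)^{-1}P .
\]
The range of $(A+it)Y(t)$ is supported within distance $R$ of the two ends, and $\|Y(t)\|\le C\min(|t|^{-1},t^{-2})$. So $\sum w_j^p\le CL$.

(b) Suppose that $x_*=x$; otherwise exchange the two sides and take adjoints. Take $A=\cQ_x$, $\varepsilon=1/x$ and $Y(t)=\bigl((\cQ_N+it)^{-1}\bigr)^{(x)}$. The range of $(A+it)Y(t)$ is supported on the last $R$ sites before the cut, and $Y$ obeys the same norm bound as in~(a). So $\sum w_j^p\le C\log(2x)$.

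(c) Let $\varphi(E)=E/\sqrt{E^2+m^2}$. Multiply the function $Y(t)$ of part~(b) by the difference of the two densities in~(\ref{sgn}). All the $w_j$ remain bounded, and $w_j\le C(m/2^j\varepsilon)^2$ when $2^j\varepsilon\ge2m$. Hence
\[
\bigl\|\bigl(\sgn\cQ_N-\varphi(\cQ_N)\bigr)^{(x)}\bigr\|_p^p\le C\log(mx_*)\le C\log L .
\]
The function $\varphi$ is analytic and bounded in the strip $|\operatorname{Im}E|\le m/2$, uniformly in $m$. By Bernstein's theorem, on $[-\|q\|_\infty,\|q\|_\infty]$ it is within $CNe^{-L^2/C}$ of a polynomial of degree $\lfloor x_*/2R\rfloor$. The block across the cut of such a polynomial in $\cQ_N$ does not involve the ends of the chain, so it is the same as for $\cQ_\infty$. Thus $\varphi(\cQ_N)^{(x)}$ differs by $o(1)$ in $\|\cdot\|_p^p$ from the corresponding block of $\varphi(\cQ_\infty)$. The upper right corner of $\varphi(\cQ_\infty)$ is $T[h_m]$, and~(c) follows.
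\end{proof}

\setcounter{equation}{0}
\renewcommand{\theequation}{B.\arabic{equation}}
\section*{Appendix B. Pairs at a given distance from the cut}
\addcontentsline{toc}{section}{Appendix B. Pairs at a given distance from the cut}

In this appendix we prove lemma~\ref{l:cells}. We begin in the continuum, with the Hilbert transform $\mathcal HF(\xi)=\pi^{-1}\,\mathrm{p.v.}\!\int F(\xi')\,d\xi'/(\xi-\xi')$. Let $F^\pm$ equal $|\xi|^{-1/2+i\beta/\pi}$ for $\pm\xi>0$ and vanish otherwise. For $0<\operatorname{Re}s<1$ one has
\[
\mathrm{p.v.}\!\int_0^\infty\frac{\xi^{s-1}\,d\xi}{1-\xi}=\pi\cot\pi s,\qquad
\int_0^\infty\frac{\xi^{s-1}\,d\xi}{1+\xi}=\frac\pi{\sin\pi s},
\]
and these integrals give
\begin{equation}\label{mellin}
\mathcal HF^\pm=\mp i\tanh\beta\,F^\pm\mp\sech\beta\,F^\mp .
\end{equation}
In the variable $\log|\xi|$, the operator $\mathcal H$ is thus a $2\times2$ Fourier multiplier with bounded Lipschitz entries.

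Now restrict $F^\pm$ to $1\le|\xi|\le e^\ell$ and multiply it by $\sqrt{2/\ell}$. By Plancherel's theorem, (\ref{mellin}) still holds up to an error whose squared norm is at most
\[
\frac C\ell\int_{\mathbb R}\frac{\min(1,k^2)}{k^2}\,dk=O(1/\ell),
\]
uniformly in $\beta$. For $\beta=2\pi^2k/\ell$, $k\ge1$, the real and imaginary parts $C^\pm$, $S^\pm$ of these functions form an orthonormal family. Each value of $\beta$ yields two pairs,
\[
(f^-,f^+,h^-,h^+)=(S^-,-C^+,C^-,-S^+)\quad\text{and}\quad(C^-,S^+,-S^-,-C^+).
\]
Taking real and imaginary parts in~(\ref{mellin}) shows that $\|\mathcal Hf^\pm-\tilde f^\pm\|=O(\ell^{-1/2})$, in the notation of~(\ref{pair}). We take $\ell$ so large that this is less than $\delta/2$.

To pass to the lattice, define the contraction $J_s:L^2(\mathbb R)\to\ell^2(\mathbb Z)$ by
\[
(J_sF)_j=\sqrt s\int_{(j-1)/s}^{j/s}F(\xi)\,d\xi .
\]
Let $e^{-i\theta_0}$ be a zero of $q$. Near $\theta_0$ we have $g(e^{-i\theta})=-ie^{i\theta_1}\sgn(\theta-\theta_0)+O(|\theta-\theta_0|)$ for some real $\theta_1$. Therefore, for every $F\in L^2(\mathbb R)$,
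\begin{equation}\label{lattice}
\bigl\|T[g]\bigl(e^{i\theta_0j}J_sF\bigr)-e^{i(\theta_0j+\theta_1)}J_s\mathcal HF\bigr\|\to0,\qquad s\to\infty .
\end{equation}
Indeed, if $\hat F\in C_c^\infty(\mathbb R\setminus\{0\})$, then for large $s$ the Fourier series of $J_sF$ is $\sqrt s\,\hat F(s\theta)(1+o(1))$, and~(\ref{lattice}) follows. The general case follows by density. The same argument shows that $J_s$ is asymptotically isometric, and that modulations by different frequencies are asymptotically orthogonal.

If $\theta_0$ is $0$ or $\pi$, then $e^{i\theta_1}=\pm1$ because $q$ is real. In this case we use the pair of real sequences $(e^{i\theta_0j},e^{i(\theta_0j+\theta_1)})$. For two conjugate zeros $e^{\pm i\theta_0}$ we use the two pairs
\[
\sqrt2\,\bigl(\cos\theta_0j,\ \cos(\theta_0j+\theta_1)\bigr),\qquad
\sqrt2\,\bigl(\sin\theta_0j,\ \sin(\theta_0j+\theta_1)\bigr).
\]
This gives $\nu$ pairs of sequences $(\chi,\chi')$. For each of them and each continuum pair, form the vectors $\chi J_sf^\pm$ and $\chi'J_sh^\pm$. They are finite in number, have the required supports, and form two asymptotically orthonormal families. Orthonormalizing each family on each side of the cut changes them by $o(1)$ as $s\to\infty$. By~(\ref{lattice}), the resulting system has all three properties for large $s$. \qed

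\end{document}
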